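# Anderson localization for the Newtonian and other renormalized Poisson potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega(dx)$ be a Poisson field on $\mathbb R^d$, $d\ge2$, and let $\overline V$ be the renormalized potential that it generates through a shape function with tail $|x|^{-p}$. We study the spectral type of
$$H=-\tfrac12\Delta+\theta\overline V,\qquad\theta\ne0 .$$
For $d/2-1<p<d/2$, the spectrum is almost surely pure point and fills the real line. The eigenfunctions decay superexponentially, and dynamical localization holds at all energies. This range contains the Newtonian (Coulomb) potential in $\mathbb R^3$. For every $p>d/2$, we prove exponential and strong dynamical localization at the lower end of the spectrum. The shape function need not be integrable at infinity.

## 1. Introduction

Place a unit mass at each point of a Poisson field $\omega(dx)$ on $\mathbb R^d$ with Lebesgue intensity, and let a particle move among these masses. We write $\mathbb P$ and $\mathbb E$ for the law and expectation of $\omega$, and $\mathbb E_0$ for the expectation of an independent Brownian motion $B_s$ started at $0$.

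Given a shape function $K\ge0$, the particle feels the potential $\int K(y-x)\,\omega(dy)$. The classical theory [26] deals with compactly supported $K$. The laws of Newton and Coulomb call instead for $K(x)=|x|^{-p}$ with $p=d-2$, and the integral diverges whenever $p\le d$. Chen and Kulik [6] removed the divergence for $d/2<p<d$ by subtracting a uniform background:
$$\overline V(x)=\int_{\mathbb R^d}\frac1{|y-x|^p}\,[\omega(dy)-dy].\tag{1.1}$$
The Hamiltonian
$$H=-\tfrac12\Delta+\theta\overline V\tag{1.2}$$
governs both the parabolic Anderson model $\partial_tu=-Hu$ and the Schrödinger evolution $e^{-itH}$. Chen [5] proved that almost surely, with explicit constants $c>0$,
$$\log\mathbb E_0\exp\Big\{-\theta\int_0^t\overline V(B_s)\,ds\Big\}\sim\begin{cases}c\,t(\log t)^{(d-p)/d},&\theta>0,\\[2pt] c\,t\Big(\dfrac{\log t}{\log\log t}\Big)^{2/(2-p)},&\theta<0,\ p<2.\end{cases}\tag{1.3}$$
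Fukushima [15] treated the summable tails $d<p<d+2$.

The laws (1.3) come from the principal eigenvalue of $H$ in a large box, which is produced by a small island. The picture behind them is Anderson localization: the low-energy states of $H$ should be eigenfunctions, each concentrated on one island. Logarithmic asymptotics cannot confirm this picture, and they do not even show that $H$ has an eigenvalue. Our first question is whether the picture is true.

The second question concerns the example that motivates the model. The Newtonian potential in $\mathbb R^3$ has $p=1<d/2$, so (1.1) does not exist. The force and the potential differences do exist (see [4]), and hence so does the Hamiltonian with potential
$$\int_{\mathbb R^3}\Big(\frac1{|y-x|}-\frac1{|y|}\Big)[\omega(dy)-dy].\tag{1.4}$$
It describes an electron among unscreened random charges in a neutralizing background. We ask for its spectral type.

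The closest known results are the following.

- For Poisson potentials with compactly supported $K$, Stolz [25] proved localization in $d=1$. Germinet, Hislop and Klein [16, 17] proved it at low energies in every dimension.
- Power tails have been treated when the scatterers are attached to a lattice. Kirsch, Stollmann and Stolz [20] need a decay exponent that at least exceeds $2d$; see also Zenk [28]. Chulaevsky [8, 9, 10] developed the theory for summable tails, down to $p>d$.
- Fischer, Leschke and Müller [13] treat Gaussian potentials whose correlations decay fast enough. On $\mathbb Z^d$, the method of Aizenman and Molchanov [2] allows long correlations if the conditional single-site laws are regular.

None of these applies to (1.1) or (1.4). The correlations of (1.1) decay like $|x|^{d-2p}$, which can be an arbitrarily small power. In (1.4), the fluctuations caused by distant masses do not decay at all. We know of no earlier localization theorem for either potential.

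## 2. Main theorems and strategies

Throughout, $d\ge2$, $\theta\ne0$, $p>d/2-1$, $p\neq d/2$, and
$$h=\frac d2-p .$$
The shape function is a Borel function with
$$K(x)=|x|^{-p}\quad(|x|\ge1),\qquad 0\le K(x)\le C|x|^{-q}\quad(|x|<1),\tag{2.1}$$
where $0<q<d$ if $\theta>0$, and $0<q<2$ if $\theta<0$. This covers both cases of (1.3), the shape $|x|^{-p}\wedge1$ of [15], and the Newtonian shape in $\mathbb R^3$.

Fix a smooth nonincreasing function $\alpha$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $K_*(x)=|x|^{-p}(1-\alpha(|x|))$ and
$$\overline V(x)=\begin{cases}\displaystyle\int K(y-x)\,[\omega(dy)-dy],&p>d/2,\\[6pt]\displaystyle\int\{K(y-x)-K_*(y)\}\,[\omega(dy)-dy],&p<d/2.\end{cases}\tag{2.2}$$
These integrals are constructed in Section 3. By Lemma A.1, the operator (1.2) is almost surely self-adjoint on its maximal domain.

We write $\|u\|_A$ for the $L^2$-norm of $u$ on $A$, and $C_x=x+[-\frac12,\frac12)^d$. For a compact interval $I$, let
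$$\Gamma_I(A,A')=\sup_{|f|\le1_I}\|1_A\,f(H)\,1_{A'}\|,$$
where the supremum is over Borel functions. In particular, $\Gamma_I(A,A')$ bounds $\|1_Ae^{-itH}1_I(H)1_{A'}\|$ for all times $t$.

**Theorem 2.1.** *Under $d/2-1<p<d/2$, the following hold almost surely.*

(i) *The spectrum of $H$ is $\mathbb R$, and it is pure point.*

(ii) *For every $\gamma<1+h/2$, every eigenfunction $\psi$, every compact interval $I$ and every bounded set $A$,*
$$\|\psi\|_{\{|x|\ge s\}}=O(e^{-s^\gamma}),\qquad\Gamma_I(\{|x|\ge s\},A)=O(e^{-s^\gamma})\qquad(s\to\infty).\tag{2.3}$$

For $p>d$, put $E_*=-\theta\int K(x)\,dx$.

**Theorem 2.2.** *Under $p>d/2$, the spectrum $\Sigma$ of $H$ is almost surely $[E_*,\infty)$ if $\theta>0$ and $p>d$, and it is $\mathbb R$ otherwise. There are nonrandom constants $E_0>\inf\Sigma$ and $m,\zeta>0$ with the following properties.*

(i) *Almost surely, the spectrum in $(-\infty,E_0]$ is pure point, and every corresponding eigenfunction satisfies $\|\psi\|_{C_x}=O(e^{-m|x|})$.*

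(ii) *For every compact interval $I\subset(-\infty,E_0]$ there is a constant $C(I)$ such that*
$$\mathbb E\,\Gamma_I(C_x,C_{x'})\le C(I)\exp\{-|x-x'|^\zeta\},\qquad x,x'\in\mathbb Z^d.\tag{2.4}$$

The potential (1.4) differs from (2.2) by a finite random constant. Taking $d=3$ and $p=1$ in Theorem 2.1 therefore gives the following.

**Corollary 2.3.** *Let $\overline V$ be the Newtonian potential (1.4) and let $\theta\ne0$. Almost surely, $L^2(\mathbb R^3)$ has an orthonormal basis of eigenfunctions of $H$, the eigenvalues are dense in $\mathbb R$, and (2.3) holds for every $\gamma<5/4$.*

Thus unscreened Coulomb disorder in three dimensions has no mobility edge, at any coupling and for either sign of the charges. For short-range disorder in three dimensions, extended states are expected, and the recent preprint [22] obtains them for the lattice model. We do not treat the marginal exponent $p=d/2$, nor high energies when $p>d/2$.

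We now describe the two strategies.

For $p<d/2$, the potential fluctuates by $R^h$ on the scale $R$. With probability bounded below, the masses at distance of order $R$ build a spherical wall of height $R^h$ and thickness $R$. Tunnelling through it costs a factor $\exp\{-cR^{1+h/2}\}$. The use of barriers goes back to Simon and Spencer [24] and to Kirsch, Molchanov and Pastur [19]; see also [18]. Walls alone do not exclude singular continuous spectrum, because the compartments between them may resonate. We remove the resonances by sliding one mass along a ray, which moves nearby eigenvalues faster than remote ones. That long tails help to regularize eigenvalue distributions is a theme of [8, 10].

For $p>d/2$, we use a multiscale analysis in the tradition of [14, 11], with a radial descent as in [7]. The usual induction multiplies the probabilities that several distant boxes are bad. Here this step fails, since the influence of one box on another is far larger than the width of a resonance.

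Instead we unfold the whole induction into a tree, whose leaves are boxes of many different sizes, and estimate the probability of the tree at once. Each resonant leaf receives its own sliding mass. The map from the positions of these masses to the eigenvalues has a diagonally dominant Jacobian. It is therefore injective, and its determinant is bounded below by a product. This gives a product bound for eigenvalues that are not independent (Lemma 5.2). A change of variables was used for a Wegner estimate with dependent potentials in [12]. What we need here is a joint bound, uniform in the number and the sizes of the boxes.

Section 3 contains the estimates for Poisson integrals and the construction of the walls. Section 4 collects the deterministic tools, and Section 5 the eigenvalue estimates. Localization is proved in Section 6 for $p<d/2$ and in Section 7 for $p>d/2$. The Appendix deals with self-adjointness and identifies the spectrum as a set. The positive constants $c,C$ may change from line to line and never depend on a length scale.

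## 3. Estimates for Poisson integrals

Write $K=\sum_{j\ge0}K_j$, where $K_0=K-K_*$ and
$$K_j(x)=2^{-jp}\Phi(2^{-j}x),\qquad\Phi(x)=|x|^{-p}\{\alpha(|x|)-\alpha(2|x|)\},\qquad j\ge1 .$$
The function $\Phi$ is smooth, and $K_j$ vanishes for $|x|\ge2^{j+1}$. Set $V_j(x)=\int K_j(y-x)[\omega(dy)-dy]$. The precise meaning of (2.2) is
$$\overline V=V_0+U,\qquad U=\begin{cases}\sum_{j\ge1}V_j,&p>d/2,\\ \sum_{j\ge1}\{V_j-V_j(0)\},&p<d/2.\end{cases}\tag{3.1}$$
The bounds below show that these series converge locally uniformly, almost surely.

For a Borel function $0\le g\le2$, let $V_j^g$ and $U^g$ denote the same objects for a Poisson field with intensity $g(y)\,dy$, compensated by $g(y)\,dy$.

**Lemma 3.1.** *Let $g$ vanish outside $B(0,\rho)$, where $1\le\rho\le\infty$. For $j\ge1$ and any cube $Q$ of side $2^j$, the variable*
$$X=2^{jp}(2^j\wedge\rho)^{-d/2}\sup_Q\big(|V_j^g|+2^j|\nabla V_j^g|\big)$$
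*satisfies $\mathbb Ee^{X/C}\le C$.*

*Proof.* Let $\mu$ be a multi-index with $|\mu|\le d+1$. The variable $2^{jp+j|\mu|}(2^j\wedge\rho)^{-d/2}\partial^\mu V_j^g(x)$ is the compensated integral of a function $f$ with $|f|\le C$ and $\int f^2g\le C$. Its exponential moments of order $\pm1$ equal $\exp\int(e^{\pm f}-1\mp f)g\le C$.

By the embedding $W^{d,1}\subset L^\infty$ on the unit cube, $X$ is at most $C$ times the average of the absolute values of these variables over $\mu$ and $x\in Q$. Now apply Jensen's inequality. ∎

Covering a ball by cubes gives
$$\mathbb P\Big\{\sup_{B(x,R)}|V_j|>2^{jh}s\Big\}\le C(1+2^{-j}R)^de^{-s/C}.\tag{3.2}$$
Moreover, the maximum of $n$ variables like $X$ has expectation at most $C\log(2n)$. For $p>d/2$ and $R\ge1$, this yields $\mathbb E\sup_{B(0,R)}|U|\le C\log(2R)$.

**Lemma 3.2.** *Assume $0<h<1$, and let $R,\rho\ge1$.*

(a) $\mathbb E\sup_{B(0,R)}|U^g|\le CR^h$.

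(b) *If $g=0$ outside $B(0,\rho)$, then $\mathbb E\sup_{\mathbb R^d}|U^g|\le C\rho^h$.*

(c) *If $g=0$ on $B(0,\rho)$ and $\rho\ge2R$, then $\mathbb E\sup_{B(0,R)}|U^g|\le CR\rho^{h-1}$.*

*Proof.* By Lemma 3.1,
$$\mathbb E\sup_{B(0,R)}|V_j^g-V_j^g(0)|\le\begin{cases}C2^{jh}\log(2^{1-j}R),&2^j\le R,\\ CR\,2^{j(h-1)},&2^j\ge R/2.\end{cases}$$
Summing over $j$ gives (a). In (c), only the terms with $2^j\ge\rho/4$ are nonzero.

In (b), $V_j^g$ vanishes outside $B(0,\rho+2^{j+1})$. The terms with $2^j\le\rho$ contribute $C\rho^h$ as before. Each remaining term contributes at most $C\rho^{d/2}2^{-jp}$, and these also sum to $C\rho^h$. ∎

For a bounded set $D$, put $N(D)=1+\sup_{x\in D}\omega(B(x,4))$. Markov's inequality, the Poisson tail, and the Borel–Cantelli lemma along dyadic $R$ show that in both ranges of $p$, almost surely,
$$\sup_{B(0,R)}|U|=o(R),\qquad N(B(0,R))\le\log R\ \text{ for large }R.\tag{3.3}$$

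Let $S_R=\{R<|x|<2R\}$. We call $R\in\{2,4,8,\dots\}$ a *wall* if $\theta U\ge R^h$ on $S_R$.

**Theorem 3.3.** *Assume $0<h<1$ and let $\delta>0$. Almost surely, $[L,L^{1+\delta}]$ contains a wall for every sufficiently large $L$.*

*Proof.* As $\delta$ is arbitrary, it suffices to consider $L=2^k$. Let $\Lambda$ be the least power of $2$ with $\Lambda^{h\wedge(1-h)}\ge k^3$. For $0\le i<n=\lfloor\delta k/(2\log_2\Lambda)\rfloor$, put
$$R_i=L\Lambda^{2i}\le L^{1+\delta},\qquad G_i=\{R_i/\Lambda\le|y|<R_i\Lambda\}.$$
The sets $G_i$ are disjoint. Let $U_i$ be the part of $U$ generated by $\omega(dy)-dy$ on $G_i$. By Lemma 3.2(b) and (c),
$$\mathbb E\sup_{S_{R_i}}|U-U_i|\le CR_i^h(\Lambda^{-h}+\Lambda^{h-1})\le CR_i^hk^{-3}.$$
So, outside an event of probability $O(k^{-2})$, we have $|\theta(U-U_i)|\le R_i^h$ on $S_{R_i}$ for all $i<n$.

We claim that for large $k$,
$$\mathbb P\{\theta U_i\ge2R_i^h\text{ on }S_{R_i}\}\ge c .\tag{3.4}$$
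Write $R=R_i$ and $F=\{R/8<|y|<R/4\}\subset G_i$. For a constant $b>0$, let $\mathbb Q$ be the law of the Poisson field on $G_i$ with intensity
$$g=1_{G_i}-\theta bR^{-d/2}1_F .$$
For large $k$ we have $0\le g\le2$. If $x\in S_R$ and $y\in F$, then $|y-x|\ge3|y|$. Hence, for $x\in S_R$,
$$\theta U_i(x)=\theta U^g(x)+\theta^2bR^{-d/2}\int_F\big(|y|^{-p}-|y-x|^{-p}\big)dy\ge\theta U^g(x)+cbR^h .$$
By Lemma 3.2(a), we can fix $b$ so that the event in (3.4) has $\mathbb Q$-probability at least $1/2$. Also,
$$\mathbb E\,(d\mathbb Q/d\mathbb P)^2=\exp\{\theta^2b^2R^{-d}|F|\}\le C .$$
The Cauchy–Schwarz inequality now gives (3.4).

The events in (3.4) are independent. The probability that no $R_i$ is a wall is therefore at most $O(k^{-2})+(1-c)^n$. This is summable in $k$, because $n$ is of order $k/\log k$. ∎

## 4. From local eigenvalues to localization

In this section the configuration $\omega$ is fixed and satisfies (3.3). Let
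$$Z(x)=\int K_0(y-x)\,\omega(dy)\ge0,$$
so that $V_0=Z-\int K_0$. For a bounded open set $D$, define
$$\mathcal F(D)=\Big\{f\in W_0^{1,2}(D):\int Z|f|^2<\infty\Big\},\qquad\mathcal E(f,f')=\frac12\int\nabla f\cdot\nabla\bar f'+\theta\int\overline Vf\bar f' .$$
We abbreviate $\mathcal E(f)=\mathcal E(f,f)$.

Put $a=1$ if $\theta>0$, and $a=2/(2-q)$ if $\theta<0$. Then
$$\theta\int V_0|f|^2\ge-\tfrac14\|\nabla f\|^2-CN(D)^a\|f\|^2,\qquad f\in\mathcal F(D).\tag{4.1}$$
This is clear for $\theta>0$. For $\theta<0$, use the Hardy-type inequality
$$\int|x|^{-q}|f|^2\le C\|f\|^{2-q}\|\nabla f\|^q\le\eta\|\nabla f\|^2+C\eta^{-q/(2-q)}\|f\|^2 .$$
Apply it around each Poisson point $y$ to $\alpha(|x-y|/2)f(x)$, with $\eta=c/N(D)$, and sum over $y$. This gives (4.1).

The form $\mathcal E$ is thus closed and bounded below on $\mathcal F(D)$. Its operator $H_D$ has compact resolvent. We denote the eigenvalues by $\lambda_1(D)\le\lambda_2(D)\le\cdots$ and their set by $\sigma(D)$.

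For $M\ge1$, call $D$ *$M$-tame* if
$$\mathcal E(f)\ge\tfrac14\|\nabla f\|^2-M\|f\|^2,\qquad f\in\mathcal F(D).$$
Open subsets inherit this property. By (3.3) and (4.1),
$$B(0,R)\text{ is }R\text{-tame for all large }R.\tag{4.2}$$
If $D\subset B(x,L)$ is $M$-tame, comparison with the Dirichlet Laplacian gives
$$\lambda_n(D)\ge cn^{2/d}L^{-2}-M.\tag{4.3}$$

Let $u,v\in L^2(D)$. We say that $Hu=v$ *in* $D$ if

- $\varphi u\in\mathcal F(D)$ for every Lipschitz $\varphi$ with compact support in $D$, and
- $\mathcal E(u,f)=\langle v,f\rangle$ for every $f\in\mathcal F(D)$ with compact support in $D$.

If $v=Eu$, we call $u$ an *$E$-solution* in $D$. The domain of $H$ consists of those $u\in L^2(\mathbb R^d)$ for which there is $v\in L^2(\mathbb R^d)$ with $Hu=v$ in every ball. For real $\varphi$ as above, testing with $\varphi^2u$ gives
$$\mathcal E(\varphi u)=\operatorname{Re}\langle v,\varphi^2u\rangle+\tfrac12\big\||\nabla\varphi|u\big\|^2.\tag{4.4}$$

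The first lemma is Agmon's estimate [1].

**Lemma 4.1.** *If $\lambda_1(D)\ge E+\kappa^2$ with $\kappa>0$, then every $E$-solution in $D$ satisfies*
$$\|u\|_{\{\operatorname{dist}(\cdot,D^c)\ge s\}}\le4e^{-\kappa s}\|u\|_D,\qquad s>0 .$$

*Proof.* For $\delta>0$, take $\varphi=\exp\{\kappa(\operatorname{dist}(\cdot,D^c)-\delta)_+\}-1$. Then $|\nabla\varphi|\le\kappa(1+\varphi)$, so (4.4) gives $\|\varphi u\|\le2^{-1/2}\|(1+\varphi)u\|_D$. Hence $\|(1+\varphi)u\|_D\le4\|u\|_D$. Let $\delta\to0$. ∎

**Lemma 4.2.** *Let $D$ be $M$-tame, $E\le M$, and $\operatorname{dist}(E,\sigma(D))\ge\varepsilon$ with $0<\varepsilon\le1$. Let $\varphi\in C_c^\infty(D)$ be real with $|\nabla\varphi|+|\Delta\varphi|\le C$. Then every $E$-solution in $D$ satisfies*
$$\|\varphi u\|\le CM^{1/2}\varepsilon^{-1}\|u\|_{\operatorname{supp}\nabla\varphi}.$$

*Proof.* Put $f=(H_D-E)^{-1}(\varphi u)$. Then $\|f\|\le\varepsilon^{-1}\|\varphi u\|$, and
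$$\tfrac14\|\nabla f\|^2\le\langle\varphi u,f\rangle+(E+M)\|f\|^2\le3M\varepsilon^{-2}\|\varphi u\|^2 .$$
Test the equation for $u$ with $\varphi f$ and integrate by parts. This gives
$$\|\varphi u\|^2=\mathcal E(\varphi u,f)-E\langle\varphi u,f\rangle=\int u\big(\nabla\varphi\cdot\nabla\bar f+\tfrac12\bar f\Delta\varphi\big).$$
The Cauchy–Schwarz inequality completes the proof. ∎

Let $A\subset D$ and $\eta,\varepsilon\in(0,1]$. We say that the pair $(A,D)$ is *$(\eta,\varepsilon)$-insulated at $E$* if $\operatorname{dist}(E,\sigma(D))\ge\varepsilon$ and every $E$-solution in $D$ satisfies $\|u\|_A\le\eta\|u\|_D$.

**Lemma 4.3.** *Suppose that at each $E\in I$, at least one of $(A,D)$ and $(A',D')$ is $(\eta,\varepsilon)$-insulated. Then*
$$\Gamma_I(A,A')\le6\big((1+|I|)\,\eta/\varepsilon\big)^{1/2}.$$

*Proof.* Let $(A,D)$ be insulated at $E$, and let $u$ be in the domain of $H$. Put $w=(H_D-E)^{-1}1_D(H-E)u$. Then $u-w$ is an $E$-solution in $D$, so
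$$\|u\|_A\le\eta\|u\|+2\varepsilon^{-1}\|(H-E)u\|.\tag{4.5}$$
Let $T$ be the closed set of $E\in I$ for which (4.5) holds for all $u$. Define $T'$ in the same way from $A'$. Then $T\cup T'=I$.

Divide $I$ into at most $1+|I|/(\eta\varepsilon)$ intervals $J$ of length at most $\eta\varepsilon$. If $J$ meets $T$, then (4.5) gives $\|1_A1_J(H)\|\le3\eta$. Therefore
$$\|1_A1_T(H)\|^2\le\sum_{J\cap T\ne\emptyset}\|1_A1_J(H)\|^2\le9(1+|I|)\eta/\varepsilon .$$
The same bound holds for $A'$ and $T'$. Finally, for $|f|\le1_I$, write $f(H)=1_T(H)f(H)+f(H)1_{I\setminus T}(H)$. ∎

The operators $1_{B(0,s)}(H+i)^{-1}$ are compact by Lemma A.1. In this situation the RAGE theorem [27, Section 5.2] says that $u$ lies in the pure point subspace if $\sup_t\|e^{-itH}u\|_{\{|x|\ge s\}}\to0$ as $s\to\infty$. Consequently,
$$\lim_{s\to\infty}\Gamma_I(\{|z|\ge s\},C_x)=0\ \text{ for all }x\in\mathbb Z^d\quad\Longrightarrow\quad H\text{ is pure point in }I.\tag{4.6}$$

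## 5. Small-ball bounds for eigenvalues

Adding a point $y$ to $\omega$ adds $K(y-\cdot)$ to $\overline V$. When $p<d/2$, it also subtracts the constant $K_*(y)$.

For $\ell\ge1$, let $Y(x,\ell)=\{y:2\ell<|y-x|<8\ell\}$. Write its points as $y=x+tw$ with $|w|=1$ and $2\ell<t<8\ell$. With $c_1=p\,9^{-p-2}$, we have
$$-\partial_tK(y-z)=p\,\frac{(y-z)\cdot w}{|y-z|^{p+2}}\ge c_1\ell^{-p-1},\qquad z\in B(x,\ell),\tag{5.1}$$
$$|\partial_tK(y-z)|\le p\,|y-z|^{-p-1},\qquad|y-z|>1.\tag{5.2}$$

We also use the multivariate Mecke formula [21, Theorem 4.4]. For finitely many disjoint bounded sets $Y_i$ and any event $\mathcal A$, it gives
$$\mathbb P\{\mathcal A;\ \omega(Y_i)\ge1\text{ for all }i\}\le\mathbb E\Big[1_{\mathcal A}\prod_i\omega(Y_i)\Big]=\mathbb E\int_{\prod_iY_i}1_{\mathcal A}\Big(\omega+\sum_i\delta_{y_i}\Big)dy.\tag{5.3}$$

**Lemma 5.1.** *There is a constant $C_1$ such that the following holds. If $D\subset B(0,\ell)$ and $D'\subset B(0,C_1\ell)^c$ are nonempty bounded open sets, then for all $n,n'$ and $\varepsilon>0$,*
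$$\mathbb P\big\{\omega(Y(0,\ell))\ge1,\ |\lambda_n(D)-\lambda_{n'}(D')|\le\varepsilon\big\}\le C\ell^{d+p}\varepsilon .$$

*Proof.* Use (5.3) with the single set $Y(0,\ell)$, and fix $\omega$ and $w$. The constant $K_*(y)$ cancels in the difference of the two eigenvalues. If $C_1$ is large, then (5.1), (5.2) and the min–max principle show that this difference is monotone in $t$, with speed at least $\frac12|\theta|c_1\ell^{-p-1}$. The admissible values of $t$ therefore have measure at most $C\ell^{p+1}\varepsilon$. Polar coordinates contribute a further factor $C\ell^{d-1}$. ∎

The next lemma takes the place of independence.

**Lemma 5.2.** *Assume $p>d/2$. Consider finitely many balls $B(x_i,\ell_i)$, $\ell_i\ge1$, whose shells $Y_i=Y(x_i,\ell_i)$ are disjoint. Put $d_{ij}=\operatorname{dist}(B(x_i,\ell_i),Y_j)$, and suppose that*
$$p\sum_{j\ne i}d_{ij}^{-p-1}\le\tfrac12c_1\ell_i^{-p-1}\qquad\text{for every }i.\tag{5.4}$$
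*Then for all nonempty open $D_i\subset B(x_i,\ell_i)$, integers $n_i\ge1$, numbers $\varepsilon_i>0$ and $E\in\mathbb R$,*
$$\mathbb P\big\{\omega(Y_i)\ge1\text{ and }|\lambda_{n_i}(D_i)-E|\le\varepsilon_i\text{ for all }i\big\}\le\prod_i\big(C\ell_i^{d+p}\varepsilon_i\big).$$
*The constant $C$ does not depend on the number of balls.*

*Proof.* Apply (5.3) with $y_i=x_i+t_iw_i$, and fix $\omega$ and the directions $w_i$. For $t\in\prod_i(2\ell_i,8\ell_i)$, define
$$F_i(t)=-\theta^{-1}\lambda_{n_i}\Big(D_i;\ \omega+\sum_j\delta_{x_j+t_jw_j}\Big),\qquad a_i=c_1\ell_i^{-p-1},\qquad b_{ij}=p\,d_{ij}^{-p-1}.$$
By (5.1), (5.2) and the min–max principle, the map $F$ is Lipschitz. Moreover, $F_i$ increases in $t_i$ with speed at least $a_i$, and it is $b_{ij}$-Lipschitz in $t_j$ for $j\ne i$. Condition (5.4) says that $\sum_{j\ne i}b_{ij}\le a_i/2$.

Given $t$ and $t'$, choose $i$ with $|t_i-t_i'|=|t-t'|_\infty$. Changing one coordinate at a time, we find
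$$|F_i(t)-F_i(t')|\ge\tfrac12a_i\,|t-t'|_\infty .$$
So the map $\widetilde F=(2F_i/a_i)_i$ does not decrease distances in the supremum norm. It is therefore injective. Wherever it is differentiable, all eigenvalues of its derivative have modulus at least $1$, and so $|\det D\widetilde F|\ge1$.

By the area formula, the preimage of a Borel set under $\widetilde F$ has volume at most that of the set. The admissible values of $t$ thus have volume at most $\prod_i4\varepsilon_i/(|\theta|a_i)$. Polar coordinates contribute $\prod_iC\ell_i^{d-1}$. ∎

## 6. Localization at all energies

In this section we prove Theorem 2.1, except for the identity $\sigma(H)=\mathbb R$, which is Lemma A.3.

Fix $0<\gamma<1+h/2$. Choose $\delta\in(0,1/12)$ with $(1-3\delta)(1+h/2)>\gamma$, and let $s$ run through the powers of $2$. Consider all triples of powers of $2$ with
$$s^{1-3\delta}\le r\le s^{1-2\delta},\qquad s^{1-\delta}\le R\le s/2,\qquad2s\le R'\le s^2/2 .\tag{6.1}$$
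For each triple, put
$$A=B(0,r)\subset D=B(0,2r),\qquad A'=\{s\le|x|\le2s\}\subset D'=\{R<|x|<2R'\}.$$

*Step 1: the two spectra are separated.* Let $\varepsilon=s^{-(9d+p+2)}$. Apply Lemma 5.1 with $\ell=2r$. The probability that $|\lambda_n(D)-\lambda_{n'}(D')|\le2\varepsilon$ for some triple and some $n,n'\le s^{4d}$ is at most
$$C(\log s)^3\big(s^{8d}s^{d+p}\varepsilon+e^{-cs}\big).$$
This is summable over $s$, so almost surely the event fails for all large $s$.

By (4.2), $D$ and $D'$ are $s^2$-tame. By (4.3), their eigenvalues with index larger than $s^{4d}$ exceed $cs^4-s^2$. Hence, almost surely, for all large $s$, all triples (6.1) and all $|E|\le s^{h/2}$,
$$\max\big\{\operatorname{dist}(E,\sigma(D)),\ \operatorname{dist}(E,\sigma(D'))\big\}\ge\varepsilon.\tag{6.2}$$

*Step 2: the walls insulate.* By Theorem 3.3, for large $s$ we can choose the triple so that $r$, $R$ and $R'$ are all walls. Let $\rho$ be one of them, and let $|E|\le s^{h/2}$. By (3.3) and (4.1),
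$$\lambda_1(S_\rho)\ge\rho^h-C(\log\rho)^a\ge E+\tfrac14\rho^h .$$
By Lemma 4.1, every $E$-solution in $S_\rho$ satisfies
$$\|u\|_{\{5\rho/4\le|x|\le7\rho/4\}}\le4\exp\{-\rho^{1+h/2}/8\}\,\|u\|_{S_\rho}.\tag{6.3}$$

Note that $S_r\subset D$ and $S_R\cup S_{R'}\subset D'$. Choose radial cutoffs in $D$ and $D'$ that equal $1$ on $A$ and $A'$, respectively, and whose gradients are supported in the middle shells of (6.3). By (6.2), Lemma 4.2 applies in at least one of the two domains. So for every $|E|\le s^{h/2}$, one of $(A,D)$ and $(A',D')$ is $(\eta,\varepsilon)$-insulated at $E$, where
$$\eta=Cs\,\varepsilon^{-1}\exp\{-r^{1+h/2}/8\}\le e^{-4s^\gamma}.$$

*Step 3: conclusion.* Let $I$ be a compact interval. Since $B(0,\sqrt s)\subset A$, Lemma 4.3 gives
$$\Gamma_I\big(\{s\le|x|\le2s\},\,B(0,\sqrt s)\big)\le e^{-s^\gamma}$$
for all large $s$. We sum over dyadic shells. As $\gamma<1+h/2$ was arbitrary, this proves the second bound in (2.3). By (4.6), the spectrum is pure point.

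Finally, let $\psi$ be a normalized eigenfunction with eigenvalue $E$. For large $s$ we have $|E|\le s^{h/2}$ and $\|\psi\|_A\ge1/2>\eta$. Thus $(A,D)$ is not insulated at $E$, and so $(A',D')$ is. It follows that $\|\psi\|_{A'}\le e^{-4s^\gamma}$. Summing over shells gives the first bound in (2.3). ∎

## 7. Localization at low energies

In this section we prove Theorem 2.2, except for the description of $\Sigma$, which is Lemma A.2. Now $h<0$. Set
$$\nu=\min\Big\{-\frac h4,\ \frac1{4p},\ \frac1{2a}\Big\},\qquad\beta=\frac\nu4<\frac1{16},$$
$$L_k=L_0^{2^k}=2^{j_k},\qquad\varepsilon_k=\exp\{-L_k^\beta\},\qquad J_k=\lceil2L_k^\beta\rceil .$$
Here $L_0$ is a power of $2$. It is taken so large that the inequalities below hold for every $k\ge0$. Put
$$E_0=\begin{cases}E_*+L_0^{-1/2},&\theta>0\text{ and }p>d,\\ -L_0-1,&\text{otherwise.}\end{cases}$$

### 7.1. Bad boxes

A *box* is a pair $(k,x)$ with $k\ge0$ and $x\in\mathbb Z^d$. We call it *normal* if

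- (N1) $\sup_{B(x,L_k)}|V_j|\le2^{jh}L_k^\nu$ for $1\le j\le j_k$;
- (N2) $N(B(x,L_k))\le L_k^\nu$;
- (N3) $\omega(B(z,L_k^\nu))\ge1$ for every $z\in B(x,5L_k)$.

Normality depends only on the points of $\omega$ in $B(x,8L_k)$, and it implies $\omega(Y(x,L_k))\ge1$. By (3.2) and the Poisson tail bounds,
$$\mathbb P\{(k,x)\text{ is not normal}\}\le CL_k^{d+1}e^{-cL_k^\nu}\le\exp\{-L_k^{2\beta}\}.\tag{7.1}$$

We call $(k,x)$ *calm* if $\sum_{j>j_k}\sup_{B(x,L_k)}|V_j|\le2^{-k}$. Applying (3.2) with $s=2^{-jh/2}$ for each $j>j_k$, we get
$$\mathbb P\{(k,x)\text{ is not calm}\}\le\varepsilon_k.\tag{7.2}$$

Two consequences will be used. First, by (4.1) and $\nu a\le1/2$,
$$(k,x)\text{ normal and calm}\quad\Longrightarrow\quad B(x,L_k)\text{ is }L_k\text{-tame}.\tag{7.3}$$
Second, $\sum_{j>j_k}2^{jh}L_{k+1}^\nu\le CL_k^{h/2}\le2^{-k-1}$. Therefore
$$(k+1,x)\text{ normal and calm},\ \ B(y,L_k)\subset B(x,L_{k+1})\quad\Longrightarrow\quad(k,y)\text{ calm}.\tag{7.4}$$

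Let $\tau\in\{1,2\}$. A box $(k,x)$ is *$(E,\tau)$-resonant* if it is normal and
$$|\lambda_n(B(x,r))-E|\le\tau\varepsilon_k\qquad\text{for some integers }1\le r\le L_k,\ 1\le n\le L_k^{2d}.$$
By induction on $k$, we call $(k,x)$ *$(E,\tau)$-bad* if at least one of the following holds:

- it is not normal;
- it is $(E,\tau)$-resonant;
- $k\ge1$, and there are $J_{k-1}$ boxes $(k-1,y)$ that are $(E,\tau)$-bad, with centers in $B(x,L_k)$ at mutual distances at least $L_{k-1}^{3/2}$.

Define
$$m_0=\tfrac12L_0^{-1/4},\qquad m_{k+1}=(m_k-2L_k^{2\beta-1})(1-L_k^{-1/4}).$$
Since $2\beta-1<-7/8$, we have $m_k\ge m_0/2$ for all $k$.

**Lemma 7.1.** *Let $E\le E_0$. If $(k,x)$ is calm and not $(E,1)$-bad, then $(C_x,B(x,L_k))$ is $(e^{-m_kL_k},\varepsilon_k)$-insulated at $E$.*

*Proof.* The box is normal. By (7.3) and (4.3), the eigenvalues of $B(x,r)$, $r\le L_k$, with index larger than $L_k^{2d}$ exceed $cL_k^2-L_k\ge E_0+1$. As the box is not resonant,
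$$\operatorname{dist}\big(E,\sigma(B(x,r))\big)\ge\varepsilon_k,\qquad r=1,\dots,L_k.\tag{7.5}$$
It remains to bound the $E$-solutions. We do this by induction on $k$.

*The case $k=0$.* We claim that $\lambda_1(B(x,L_0))\ge E_0+L_0^{-1/2}$. If $E_0=-L_0-1$, this follows from (7.3). If $\theta>0$ and $p>d$, then
$$\theta\overline V(z)=E_*+\theta\int K(y-z)\,\omega(dy).$$
By (N3), each $z\in B(x,L_0)$ has a Poisson point at a distance between $L_0^\nu$ and $3L_0^\nu$. Hence $\theta\overline V(z)\ge E_*+\theta3^{-p}L_0^{-1/4}$, and the claim follows again. Lemma 4.1 with $\kappa=L_0^{-1/4}$ now gives the required bound.

*From $k$ to $k+1$.* Write $L=L_k$, and let $u$ be an $E$-solution in $B(x,L^2)$. Among the centers $y\in B(x,L^2)$ of bad boxes $(k,y)$, take a maximal $L^{3/2}$-separated family. It has fewer than $J_k$ members, and each such center lies within $L^{3/2}$ of one of them.

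Put $r_i=i(L+2d)$. Call an index $1\le i\le L-2d-1$ *clear* if $(k,y)$ is not bad whenever $C_y$ meets the shell $\{r_i\le|z-x|\le r_i+1\}$. At most $3J_kL^{1/2}$ indices are not clear. So at least $L(1-L^{-1/4})$ indices are clear.

Let $i$ be clear, and let $C_y$ meet its shell. Then $B(y,L)\subset B(x,r_{i+1})\subset B(x,L^2)$. By (7.4) the box $(k,y)$ is calm, and the induction hypothesis gives
$$\|u\|_{C_y}\le e^{-m_kL}\|u\|_{B(x,r_{i+1})}.$$
There are at most $CL^{2d}$ such cubes. By (7.3) and (7.5), we may apply Lemma 4.2 in $B(x,r_i+1)$, with a cutoff equal to $1$ on $B(x,r_i)$. We obtain
$$\|u\|_{B(x,r_i)}\le CL^{d+1}\varepsilon_{k+1}^{-1}e^{-m_kL}\|u\|_{B(x,r_{i+1})}\le e^{-m_kL+2L^{2\beta}}\|u\|_{B(x,r_{i+1})}.$$
For the other indices we use $\|u\|_{B(x,r_i)}\le\|u\|_{B(x,r_{i+1})}$. Combining all these inequalities gives $\|u\|_{C_x}\le e^{-m_{k+1}L^2}\|u\|_{B(x,L^2)}$. ∎

### 7.2. The probability of two bad boxes

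**Lemma 7.2.** *If $|x-x'|\ge L_k^{3/2}$, then for every $E$,*
$$\mathbb P\{(k,x)\text{ and }(k,x')\text{ are both }(E,2)\text{-bad}\}\le\varepsilon_k^{3/2}.$$

*Proof.* A *certificate* for $(k,x)$ is a deterministic tree of boxes with root $(k,x)$, in which each vertex $(l,y)$ is of one of two kinds:

- a leaf, labelled "not normal" or "resonant";
- a vertex with $J_{l-1}$ children of level $l-1$, whose centers lie in $B(y,L_l)$ and are $L_{l-1}^{3/2}$-separated.

The certificate *occurs* if each leaf has the property in its label, where resonant means $(E,2)$-resonant. By induction on $k$, every bad box has a certificate that occurs.

Fix one certificate for $(k,x)$ and one for $(k,x')$, and consider their leaves together. We show that
$$\mathbb P\{\text{both certificates occur}\}\le\prod_{\text{leaves }(l,y)}\varepsilon_l^{4/5}.\tag{7.6}$$

Say that two leaves $(l,y)$ and $(l',y')$ *split at level $n$* if they descend from two distinct siblings of level $n$. For this purpose the two roots count as siblings, and a vertex descends from itself. Any two distinct leaves split at some level $n\ge l\vee l'$.

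The center of a descendant of a box of level $n$ lies within $L_n+L_{n-1}+\cdots\le2L_n$ of the center of that box. Hence
$$\operatorname{dist}\big(B(y,8L_l),\,B(y',8L_{l'})\big)\ge L_n^{3/2}-20L_n\ge\tfrac12L_n^{3/2}.\tag{7.7}$$
The number of leaves that split from a given leaf at level $n$ is at most
$$\prod_{i\le n}J_i\le\prod_{i\le n}L_i^{2\beta}\le L_n^{4\beta}\le L_n^{1/4}.$$
For a leaf of level $l$, the sum in (5.4) is therefore at most
$$\sum_{n\ge l}L_n^{1/4}\big(\tfrac12L_n^{3/2}\big)^{-p-1}\le CL_l^{-1/4}L_l^{-p-1}.$$
Thus Lemma 5.2 applies to the balls $B(y,L_l)$ of the resonant leaves. We sum its bound over the radius and the eigenvalue index at each of these leaves. The probability $P_1$ that all of them are resonant satisfies
$$P_1\le\prod_{\text{resonant leaves}}CL_l^{3d+p+1}\varepsilon_l .$$

By (7.7), the normality events of different leaves are independent. By (7.1), the probability $P_2$ that none of the remaining leaves is normal satisfies
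$$P_2\le\prod_{\text{remaining leaves}}\exp\{-L_l^{2\beta}\}.$$
The left side of (7.6) is at most $\min\{P_1,P_2\}\le P_1^{9/10}P_2^{1/10}$. This proves (7.6).

Let $w_k$ be the sum of $\prod_{\text{leaves}}\varepsilon_l^{4/5}$ over all certificates for one box of level $k$. Then $w_0\le2\varepsilon_0^{4/5}\le\varepsilon_0^{3/4}$, and
$$w_{k+1}\le2\varepsilon_{k+1}^{4/5}+\big(CL_{k+1}^dw_k\big)^{J_k}.$$
If $w_k\le\varepsilon_k^{3/4}$, the last term is at most $\varepsilon_k^{J_k/2}\le\varepsilon_{k+1}$. By induction, $w_k\le\varepsilon_k^{3/4}$ for all $k$. Summing (7.6) over all pairs of certificates gives the bound $w_k^2\le\varepsilon_k^{3/2}$. ∎

### 7.3. Proof of Theorem 2.2

Let $I\subset(-\infty,E_0]$ be a compact interval, and let $|x-x'|\ge L_k^{3/2}$. The sequence $\varepsilon_k$ is decreasing. So an $(E,1)$-bad box of level $k$ is $(E',2)$-bad whenever $|E-E'|\le\varepsilon_k$.

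Apply Lemma 7.2 at each point of an $\varepsilon_k$-net of $I$ with at most $1+|I|/\varepsilon_k$ points. Together with (7.2) and Lemma 7.1, this shows that with probability at least $1-(3+|I|)\varepsilon_k^{1/2}$,
$$\begin{gathered}\text{at every }E\in I,\text{ one of }(C_x,B(x,L_k))\text{ and }(C_{x'},B(x',L_k))\\ \text{is }(e^{-m_0L_k/2},\varepsilon_k)\text{-insulated.}\end{gathered}\tag{7.8}$$

Given $x,x'$ with $|x-x'|\ge L_0^{3/2}$, choose $k$ with $L_k^{3/2}\le|x-x'|<L_k^3$. We use Lemma 4.3 on the event (7.8), and the bound $\Gamma_I\le1$ on its complement. This gives
$$\mathbb E\,\Gamma_I(C_x,C_{x'})\le C(I)\,\varepsilon_k^{1/2}\le C(I)\exp\{-\tfrac12|x-x'|^{\beta/3}\}.$$
Hence (2.4) holds with $\zeta=\beta/4$. In particular, $\sum_{x'}\Gamma_I(C_{x'},C_x)<\infty$ almost surely. By (4.6), the spectrum in $I$ is pure point. Countably many such intervals cover $(-\infty,E_0]$.

It remains to prove exponential decay. By the Borel–Cantelli lemma, the following holds almost surely. For each $x$ and all large $k$, (7.8) is true for every $x'$ with $L_k^{3/2}\le|x'-x|\le3L_k^3$.

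Let $\psi$ be a normalized eigenfunction with eigenvalue $E\in I$, and choose $x$ with $\|\psi\|_{C_x}>0$. For large $k$, the pair at $x$ is not insulated at $E$. So the pairs at all the sites $x'$ above are insulated, and
$$\|\psi\|_{C_{x'}}\le e^{-m_0L_k/2}\|\psi\|_{B(x',L_k)}\le e^{-m_0L_k/4}\max_{|x''-x'|\le2L_k}\|\psi\|_{C_{x''}}.$$
If $2L_k^{3/2}\le|y-x|<2L_k^3$, we can iterate this inequality $\lfloor|y-x|/(4L_k)\rfloor$ times, starting from $y$. We obtain
$$\|\psi\|_{C_y}\le\exp\{-m_0|y-x|/20\}.$$
These annuli cover all large $y$. Thus (i) holds with $m=m_0/20$. ∎

## Appendix

Put $\varphi_R(x)=\alpha(|x|/R)$.

**Lemma A.1.** *Almost surely, $H$ is self-adjoint, the compactly supported elements of its domain form a core, and $1_{B(0,R)}(H+i)^{-1}$ is compact for every $R$.*

*Proof.* Let $u$ be in the domain. By (4.2) and (4.4), for large $R$,
$$\|\nabla u\|_{B(0,R)}\le\|\nabla(\varphi_Ru)\|\le CR^{1/2}\big(\|u\|+\|Hu\|\big).\tag{A.1}$$
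The function $\varphi_Ru$ is in the domain, and
$$H(\varphi_Ru)=\varphi_RHu-\nabla\varphi_R\cdot\nabla u-\tfrac12u\,\Delta\varphi_R.\tag{A.2}$$
By (A.1), this converges to $Hu$ in $L^2$. So the compactly supported elements are dense in the graph norm. On them $H$ is symmetric, because $\mathcal E$ is. Hence $H$ is symmetric.

Let $v\in L^2(\mathbb R^d)$ and $z=\pm i$. Put $u_R=(H_{B(0,R)}-z)^{-1}1_{B(0,R)}v$, so that $\|u_R\|\le\|v\|$. By (4.4), for fixed $\rho$ the functions $\varphi_\rho u_R$, $R>3\rho$, are bounded in the form norm of $\mathcal F(B(0,3\rho))$. Any weak limit point $u$ of $u_R$ therefore lies in the domain and satisfies $(H-z)u=v$. Thus $H\pm i$ are onto, and $H$ is self-adjoint.

Compactness follows from (A.1) and Rellich's theorem. ∎

The limit $u$ above is unique. So the resolvent of $H$ is a weak limit of finite-volume resolvents, and it is measurable in $\omega$.

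For rapidly decaying shape functions, the next statement is known; see [3].

**Lemma A.2.** *For $p>d/2$, the spectrum of $H$ is as stated in Theorem 2.2.*

*Proof.* The operator $H$ is ergodic under translations. Its spectrum is therefore almost surely a nonrandom, nonempty closed set $\Sigma$ [23].

Let $E\in\Sigma$ and $b,\delta>0$. By Lemma A.1, if $R$ is large, then with probability at least $1/2$ there is a unit vector $u$ supported in $B(0,R)$ with $\|(H-E)u\|<\delta$. Consider two modifications of $\omega$, and let $\rho\to\infty$.

- Add $\lfloor b\rho^p\rfloor$ independent uniform points of $\{\rho<|y|<\rho+1\}$. On $B(0,R)$, this changes $\overline V$ by $b+o(1)$, uniformly.
- If $p\le d$, choose $\rho'$ with $\int_{\rho<|y|<\rho'}|y|^{-p}dy=b$, and delete all points in this shell. The sum of $|y|^{-p}$ over the deleted points has mean $b$ and variance $O(\rho^{d-2p})$. So on $B(0,R)$, this changes $\overline V$ by $-b+o(1)$, uniformly, in probability.

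Both modified fields have laws that are absolutely continuous with respect to $\mathbb P$. Their Hamiltonians thus have spectrum $\Sigma$ almost surely. Since $\delta$ is arbitrary, $E+\theta b\in\Sigma$. If $p\le d$, then also $E-\theta b\in\Sigma$, and so $\Sigma=\mathbb R$.

Now let $p>d$. Deleting all points in $B(0,\rho)$ makes $\theta\overline V$ tend to $E_*$ locally uniformly as $\rho\to\infty$. Approximate eigenfunctions of $-\frac12\Delta$ then show that $\Sigma\supset[E_*,\infty)$. For $\theta>0$ equality holds, because $\theta\overline V\ge E_*$. For $\theta<0$, the first modification gives $\Sigma=\mathbb R$. ∎

When $p<d/2$ the operator is not ergodic, and a different argument is needed.

**Lemma A.3.** *For $d/2-1<p<d/2$, almost surely $\sigma_{\rm ess}(H)=\mathbb R$.*

*Proof.* *Step 1: the essential spectrum is not empty.* The configuration seen from a site $z$ has the potential $\overline V(z+\cdot)-U(z)$. Fix $R$ and $\ell\ge1$. Call $z\in\mathbb Z^d$ *marked* if there is a unit vector $u$ supported in $B(z,R)$ with $\|(H-\theta U(z))u\|<R$. Call $z$ *isolated* if it is marked and
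$$|\theta U(z')-\theta U(z)|>1\qquad\text{for every marked }z'\text{ with }|z'-z|>\ell .$$
The probability $\pi$ that $z$ is isolated does not depend on $z$.

At most $C\ell^d$ isolated sites have $\theta U(z)$ in a given interval of length $1$. Counting the isolated sites in $B(0,L)$ and using Lemma 3.2(a), we get
$$\pi L^d\le C\ell^d(1+L^h).$$
Letting $L\to\infty$ gives $\pi=0$, for every $\ell$.

Recall that $U(0)=0$. So if $0$ is marked, then almost surely there are infinitely many marked $z$ with $|\theta U(z)|\le1$. Their vectors include an infinite orthonormal family with $\|Hu\|\le R+1$. Hence the resolvent is not compact, and $\sigma_{\rm ess}(H)\neq\emptyset$. By Lemma A.1, the probability that $0$ is marked tends to $1$ as $R\to\infty$.

*Step 2: adding points shifts the essential spectrum.* Let $H'$ be the Hamiltonian after finitely many points $y_i$ are added. We claim that
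$$\sigma_{\rm ess}(H')=\sigma_{\rm ess}(H)-\theta\sum_iK_*(y_i).\tag{A.3}$$
Let $u_n$ be unit vectors that tend weakly to $0$, with $\|(H-E)u_n\|\to0$. By local compactness and (4.4), both $u_n$ and $\nabla u_n$ tend to $0$ in $L^2_{\rm loc}$. By (A.2), the sequence $(1-\varphi_R)u_n$ has the same properties after normalization, for each fixed $R$.

Outside $B(0,R)$, we have $H'-H=-\theta\sum_iK_*(y_i)+O(R^{-p})$. A diagonal sequence with $R\to\infty$ gives one inclusion in (A.3). The other follows by exchanging $H$ and $H'$.

*Step 3: conclusion.* Fix $b>0$. Form $\omega^\rho$ by adding to $\omega$ an independent Poisson field on $\{\rho<|y|<2\rho\}$ with constant intensity
$$b\rho^{p-d}\Big/\int_{1<|y|<2}|y|^{-p}\,dy .$$
For $\rho\ge2$, the sum $\xi_\rho$ of $K_*$ over the added points has mean $b$ and variance $O(\rho^{-p})$.

The density of the law of $\omega^\rho$ with respect to $\mathbb P$ has second moment $\exp\{O(\rho^{2p-d})\}$, which tends to $1$. So this law tends to $\mathbb P$ in total variation. Moreover, $\omega^\rho=\omega$ on $B(0,\rho)$. Every random variable $F(\omega)$ is a limit in probability of variables that depend on a bounded region only. It follows that $F(\omega^\rho)\to F(\omega)$ in probability.

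Take $F=\operatorname{dist}(E,\sigma_{\rm ess}(H))$, which is finite by Step 1. By (A.3), $F(\omega^\rho)=\operatorname{dist}(E+\theta\xi_\rho,\sigma_{\rm ess}(H))$. Therefore
$$\operatorname{dist}(E+\theta b,\sigma_{\rm ess}(H))=\operatorname{dist}(E,\sigma_{\rm ess}(H))\qquad\text{a.s.}$$
Let $E$ and $b$ run through the rationals. The continuous function $\operatorname{dist}(\cdot,\sigma_{\rm ess}(H))$ is then almost surely constant. By Step 1, the constant is $0$. ∎
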